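\documentclass[a4paper,reqno]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ima}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\wick}[1]{{:}#1{:}}
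\DeclareMathOperator{\Vir}{Vir}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[The Tricritical Ising Net on Light Rays]
{The Tricritical Ising Net on the Light Rays of a Longo--Witten Deformation of the Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the chiral conformal field theory that governs an interacting integrable model at short distances, starting from nothing but its scattering operator. The model is the Longo--Witten deformation of two chiral Majorana fermions by one Blaschke factor. Zamolodchikov predicted in 1991 that it describes the flow from the tricritical to the critical Ising model. We prove that its observables on a light ray form the Virasoro net with central charge $7/10$, while the scattered waves have central charge $1/2$. In particular, the sum rule for the difference of the central charges holds with the exact value $1/5$. As an application, every symmetric inner function gives an element of the Longo--Witten semigroup of the tricritical Ising net, and the functions $\e^{-\ima t/p}$ extend this net to a massive Haag--Kastler net in two dimensions.
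\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A quantum field theory can be described by the von Neumann algebras of the observables localized in regions of space-time. In two dimensions such a description can be generated from the algebra of one wedge, the translations and the vacuum \cite{Bo}, and the wedge algebra can often be written down in terms of a scattering operator \cite{Le}. A model obtained in this way is known at large distances by construction. Its behaviour at short distances is hidden in relative commutants and is much harder to determine.

Longo and Witten \cite{LW} attached to a conformal net $\A$ a semigroup $\cE(\A)$ of endomorphisms of the half-line algebra which commute with translations. For the $\mathsf U(1)$-current and the Ising net they found elements indexed by symmetric inner functions. Bischoff \cite{Bi} did the same, under a H\"older condition, for lattice nets and for level 1 loop group nets of simply laced groups. His paper closes by asking how the semigroup is related to integrable models, and whether it can lead from a conformal net to a massive theory. The second question calls for the inner functions $\e^{-\ima t/p}$, which the H\"older condition excludes. In \cite{Ta,BT1} Longo--Witten endomorphisms were used to build massless wedge-local models with non-trivial scattering.

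Both questions lead to the net of observables localized in segments of a light ray. This net does not see the mass scale of the model, so it should be the chiral part of the conformal theory at short distances. For Lechner's models it was studied by Bostelmann, Lechner and Morsella \cite{BLM}, who identified it for the constant scattering functions $\pm1$ and left open whether it is non-trivial otherwise. Bischoff and Tanimoto \cite{BT2} explained that matching it with a known conformal net would produce Longo--Witten endomorphisms and new models, and noted that no non-trivial example was available.

Physics offers many predictions for such a match. A basic one is due to Al.~B.~Zamolodchikov \cite{Za}, following \cite{KMS}. Let a right moving and a left moving Majorana fermion with momenta $p$ and $q$ scatter with the phase
\[
  \varphi(pq)=\frac{1+\ima pq}{1-\ima pq}.
\]
Then the theory should interpolate between the Ising model ($c=1/2$) at large distances and the tricritical Ising model ($c=7/10$) at short distances. The evidence comes from the thermodynamic Bethe ansatz and from a numerical evaluation of the first terms of a form factor series \cite{DMS}.

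The goal of this work is to prove this prediction on the light rays. We show that the light ray net of the wedge-local model of \cite{Ta} with the above phase \emph{is} the Virasoro net $\Vir_{7/10}$ (Theorem \ref{thm:main}). The spectral measure of its stress-energy tensor has weight $1/2$ at mass zero and weight $1/5$ at positive mass (Corollary \ref{cor:sumrule}). To our knowledge, the light ray net of a model defined by a non-constant scattering function has not been identified before. As a consequence the whole semigroup of symmetric inner functions acts on $\Vir_{7/10}$, and we obtain a massive net from it (Theorem \ref{thm:LW} and Corollary \ref{cor:massive}). We make no statement about non-chiral fields at short distances.

Several ingredients go back to earlier work. Form factors of this model were computed in \cite{DMS}, and determinants of the Sylvester type we use appear in \cite{CFK} for a massive model with the same phase. The link between the form factor equations and commutation with wedge algebras is due to Bostelmann and Cadamuro \cite{BC}. Kozlowski \cite{Ko} proved convergence of a form factor series by viewing it as a gas of particles, and our stability bound follows an idea of Onsager \cite{On}. Counting fields by their lowest form factors goes back to Cardy and Mussardo \cite{CM}. The quadratic form that appears in this count is the one in the fermionic character formulae of \cite{KKMM}.

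In Section \ref{sec:prelim} we collect the results that we quote. In Section \ref{sec:model} we define the model and its net on a light ray.

In Section \ref{sec:ff} we construct a supercurrent as a quadratic form. The main point is an estimate which is sharp enough to restrict it to the light ray.

In Section \ref{sec:cft} we use locality to obtain an energy bound and the Neveu--Schwarz relations. We then find a null vector of weight 4, which forces $c=7/10$, and identify the net. Section \ref{sec:semigroup} contains the applications to the semigroup.

\section{Preliminaries on Half-Line Algebras and Conformal Nets}\label{sec:prelim}

\subsection{The Semigroup and Half-Sided Translations}
A \emph{conformal net} is a local M\"obius covariant net on the circle with a unique vacuum $\Omega$, as in \cite{Bi}. We regard it as a net on $\RR$ and write $\omega=\langle\Omega,\,\cdot\,\Omega\rangle$. The open upper and lower half-planes are denoted by $\CC_\pm$.

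\begin{defi}
For a conformal net $\A$, the semigroup $\cE(\A)$ consists of the unitaries $V$ which fix $\Omega$, commute with the translations and satisfy $V\A(0,\infty)V^*\subset\A(0,\infty)$. By $\cS$ we denote the semigroup of inner functions $\phi$ on $\CC_+$ with $\phi(-p)=\overline{\phi(p)}$ for almost all real $p$.
\end{defi}

\begin{thm}[\cite{Bo}, \cite{Wi,AZ,GLW}]\label{thm:hsm}
Let $\Omega$ be cyclic and separating for $\M$, with modular operator $\Delta$. Let $U(t)=\e^{\ima tP}$ with $P\geq0$ and $P\Omega=0$, and suppose that $\M_t:=\Ad U(t)(\M)\subset\M$ for $\pm t\geq0$.
\begin{enumerate}
\item Then $\Delta^{\ima s}U(t)\Delta^{-\ima s}=U(\e^{\mp2\pi s}t)$.
\item Assume the upper sign, $\ker P=\CC\Omega$, and that $\Omega$ is cyclic for $\M\cap\M_1'$. Then there is a conformal net $\A$ with translations $U$ and $\A(a,b)=\M_a\cap\M_b'$.
\end{enumerate}
\end{thm}

We also use Takesaki's theorem \cite[Theorem IX.4.2]{Tak}. A subalgebra of $\M$ is invariant under the modular group if and only if it is the range of an $\omega$-preserving conditional expectation. In this case its modular group is obtained by restriction, and it equals $\M$ if $\Omega$ is cyclic for it.

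\subsection{Quadratic Forms}
Let $\Gamma$ be a grading operator fixing $\Omega$. For a graded $*$-algebra $\cP$ of bounded operators we write $\cP^\natural$ for its graded commutant. This is the commutant of the algebra obtained by replacing each odd $X\in\cP$ by $\ima\Gamma X$. For a sesquilinear form $A$ on a dense subspace $\cD$ we write $A\eta\in\Hil$ if $\eta'\mapsto\langle\eta',A\eta\rangle$ is bounded. Commutation relations between forms and operators preserving $\cD$ are meant as identities of forms.

\begin{lem}\label{lem:form}
Let $\cP$ be unital, let $\cP$ and $\Gamma$ preserve $\cD\ni\Omega$, and let $\cP\Omega$ be dense. Let $A$ be an even or odd symmetric form on $\cD$ which graded-commutes with $\cP$ and satisfies $A\Omega\in\Hil$. Then $A\Omega=\lim x_n\Omega$ with self-adjoint $x_n\in\cP^\natural$ of the same parity as $A$.
\end{lem}
\begin{proof}
We have $AX\Omega=\pm XA\Omega\in\Hil$ for homogeneous $X\in\cP$. So $A$ defines a symmetric operator on $\cP\Omega$, whose closure $\bar A$ is affiliated with $\cP^\natural$. For $A_n=\bar A\,1_{[0,n]}(|\bar A|)$ both $A_n\Omega$ and $A_n^*\Omega$ tend to $A\Omega$. Take $x_n=(A_n+A_n^*)/2$.
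\end{proof}

\subsection{The Tricritical Ising Model}
Let $V^c$ be the universal Neveu--Schwarz vertex superalgebra \cite{Ka}. Its Virasoro modes $L_m$ have central charge $c$, and
\[
 [L_m,G_r]=(\tfrac m2-r)G_{m+r},\qquad
 \{G_r,G_s\}=2L_{r+s}+\tfrac c3(r^2-\tfrac14)\delta_{r+s,0}.
\]
From these relations one computes the Gram matrix of
\begin{equation}\label{eq:v}
 v_1=L_{-2}^2\Omega,\qquad v_2=G_{-5/2}G_{-3/2}\Omega,\qquad v_3=L_{-4}\Omega
\end{equation}
for the invariant form. Its determinant is
\begin{equation}\label{eq:gram}
 c^3\det\begin{pmatrix}4+c/2&7/2&3\\7/2&2+4c/3&3\\3&3&5\end{pmatrix}
 =\frac{c^3(10c-7)(4c+21)}{12}.
\end{equation}

The net $\Vir_c$ is generated by the exponentials of the smeared stress-energy tensor in the unitary vacuum module of the Virasoro algebra \cite{BS}.

\begin{thm}[\cite{KL}]\label{thm:KL}
The net $\Vir_{7/10}$ is completely rational, in particular strongly additive. If it is a subnet of a conformal net $\A$ with $\Vir_{7/10}(I)'\cap\A(I)=\CC$, then $\A=\Vir_{7/10}$.
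\end{thm}

\section{Massless Scattering -- Nets on Wedges and on Light Rays}\label{sec:model}

\subsection{Free Fermions and the Scattering Operator}
Let $\Hil$ be the Fermi Fock space over $L^2(\RR_+,\mathrm dp)\oplus L^2(\RR_+,\mathrm dq)$, graded by the total particle number. The creation operators of right and left movers are $a^*(p)$ and $b^*(q)$. We write vectors as
\[
 \eta=\sum_{r,l}\frac1{r!\,l!}\int\eta_{r,l}(p,q)\,a^*(p_1)\cdots a^*(p_r)b^*(q_1)\cdots b^*(q_l)\Omega ,
\]
so that $\|\eta\|^2=\sum\|\eta_{r,l}\|^2/(r!\,l!)$. The symbols $P=\sum p_i$ and $\bar P=\sum q_j$ denote both these sums and the corresponding operators. In the coordinates $u=t-x$, $v=t+x$ the translations are $\e^{\ima(uP+v\bar P)}$. The boosts are
\[
 (D(\lambda)\eta)_{r,l}(p,q)=\lambda^{(r-l)/2}\eta_{r,l}(\lambda p,q/\lambda).
\]
As $\lambda\to0$ or $\lambda\to\infty$ they converge weakly to the projection onto $\CC\Omega$.

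Put $\psi(p)=a^*(p)$ for $p>0$ and $\psi(p)=a(-p)$ for $p<0$, and define $\chi(q)$ from $b$ in the same way. For $h\in L^2(\RR)$ the operator $\psi(h)=\int h(p)\psi(p)\dd p$ is bounded, and
\[
 \{\psi(h),\psi(k)\}=\int h(-p)k(p)\dd p .
\]
We use $\hat g(p)=\int g(u)\e^{\ima pu}\dd u$. Thus the Hardy spaces $H^2_\pm$ of $\CC_\pm$ correspond to localization in $\RR_\pm$.

\begin{defi}
Let $\varphi(s)=(1+\ima s)/(1-\ima s)$. The \emph{scattering operator} $S$ multiplies $\eta_{r,l}$ by $\prod_{i,j}\varphi(p_iq_j)$. We put $\tilde\psi=S\psi S^*$ and $\tilde\chi=S\chi S^*$.
\end{defi}

The fields $\psi,\chi$ are outgoing and $\tilde\psi,\tilde\chi$ are incoming. The even part of each of them generates the Ising net $\Vir_{1/2}$. When the left movers have momenta $q$, the operator $\tilde\psi(h)$ acts as $\psi(\varphi_qh)$ with $\varphi_q(p)=\prod_j\varphi(pq_j)\in\cS$. Similarly $\tilde\chi(h)$ acts as $\chi(\varphi_ph)$.

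Let $\mathscr S_0(\RR^n)$ be the space of Schwartz functions which vanish to infinite order on the coordinate hyperplanes. Let $\cD$ consist of the vectors with finitely many non-zero components, each of which lies in $\mathscr S_0$ when extended by zero. Let $\cT_\pm=\mathscr S_0(\RR)\cap H^2_\pm$. These functions decay rapidly, and vanish to infinite order at $0$, in the closed half-plane. Multiplying rational functions by $\exp(-\epsilon(\mp\ima p)^{1/2}-\epsilon(\mp\ima p)^{-1/2})$ shows that $\cT_\pm$ is dense in $(p\pm\ima)^{-n}H^2_\pm$ for the norm $\|(1+|p|)^nh\|_2$.

\subsection{Wedge Algebras}
\begin{defi}
For $a\in\RR$ we define the unital $*$-algebras
\begin{align*}
 \cP_R(a)&\quad\text{generated by}\quad\psi(\e^{\ima ap}\cT_-)\ \text{ and }\ \tilde\chi(\cT_+),\\
 \cP_L(a)&\quad\text{generated by}\quad\tilde\psi(\e^{\ima ap}\cT_+)\ \text{ and }\ \chi(\cT_-).
\end{align*}
Their weak closures $\M_R(a)$ and $\M_L(a)$ are the algebras of the wedges $\{u<a,\,v>0\}$ and $\{u>a,\,v<0\}$.
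\end{defi}

Both $\cP_R(a)$ and $\cP_L(a)$ preserve $\cD$ and $C^\infty(P)=\bigcap_n\operatorname{Dom}P^n$. The next statement is essentially contained in \cite{Ta,BT1}.

\begin{prop}\label{prop:wedge}
The vector $\Omega$ is cyclic for $\cP_R(a)$ and $\cP_L(a)$, and $\M_L(a)^\natural=\M_R(a)$. The modular group of $\M_L(0)$ is $D(\e^{-2\pi t})$.
\end{prop}
\begin{proof}
Let $a=0$. For $k\in\cT_-$ and $h\in\cT_+$ we have $\{\psi(k),\tilde\psi(h)\}=\int k(-p)\varphi_q(p)h(p)\dd p=0$, and likewise for $\chi$ and $\tilde\chi$. Hence $\M_R(0)\subset\N:=\M_L(0)^\natural$.

The operator $S$ is trivial on states with particles of one kind only. So $\cP_L(0)\Omega$ contains the vectors $\chi(k_1)\cdots\chi(k_l)\psi(h_1)\cdots\psi(h_r)\Omega$ with $k_j\in\cT_-$ and $h_i\in\cT_+$. These are total by the Reeh--Schlieder property of the free field. The same applies to $\cP_R(0)$.

The algebra $\bigcap_{v>0}\Ad\e^{\ima v\bar P}(\N)$ is the graded commutant of $\tilde\psi(\cT_+)$ and of all $\chi(h)$. It is therefore contained in $\psi(L^2)''$, which acts faithfully on the states without left movers. There $\tilde\psi=\psi$, so by twisted duality for the free field the algebra equals $\psi(\cT_-)''$. In the same way $\bigcap_{u<0}\Ad\e^{\ima uP}(\N)=\tilde\chi(\cT_+)''$.

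By Theorem \ref{thm:hsm} both algebras are invariant under the modular group of $\N$. They generate $\M_R(0)$, so $\M_R(0)=\N$ by Takesaki's theorem. On each of them the modular group acts as that of a free field, namely by $\Ad D(\e^{2\pi t})$. This gives the last claim.
\end{proof}

The space $\cP_L(a)\Omega$ is dense, lies in $C^\infty(P)$ and is invariant under $\e^{\ima uP}$ for $u\geq0$. Hence it is a core for $P$, and so is $\cP_R(a)\Omega$.

\subsection{The Net on a Light Ray}
\begin{defi}
For $a<b$ the algebra $\cC(a,b)$ of the segment $\{a<u<b,\,v=0\}$ is the even part of $\M_L(a)\cap\M_R(b)$. Equivalently, it consists of the even operators which commute with $\cP_R(a)$ and $\cP_L(b)$.
\end{defi}

This is a local net on $\RR$, covariant under $\e^{\ima uP}$ and $D(\lambda)$. At this point it could be trivial. Translations in $v$ and the exchange of $p$ and $q$ carry it to the net on any other light ray. Replacing $\varphi(pq)$ by $\varphi(\kappa pq)$ amounts to rescaling $q$, and gives an equivalent net.

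\begin{lem}\label{lem:ray}
The space $\cK=\overline{\cC(I)\Omega}$ does not depend on the bounded interval $I$, and $\cK\cap\ker P=\CC\Omega$. There is a conformal net $\hat\cC$ on $\cK$ with translations $\e^{\ima uP}$ and $\hat\cC(I)\supset\cC(I)|_\cK$.
\end{lem}
\begin{proof}
Let $\xi\perp\cC(I)\Omega$. Since $P\geq0$, we have $\xi\perp\cC(J)\Omega$ for every $J$ shorter than $I$. Now let $J\subset\RR_+$ be arbitrary and $x\in\cC(J)\subset\M_L(0)$. The function $t\mapsto\langle\xi,D(\e^t)x\Omega\rangle$ is the boundary value of a function analytic in a strip, and it vanishes for $t\ll0$. So it vanishes identically. Using $P\geq0$ again gives the first claim.

Let $x\in\cC(I)$. A weak limit point of $\Ad\e^{\ima uP}(x)$ for $u\to\infty$ is even and commutes with all $\psi(h)$, so it lies in $\chi(L^2)''$. It also commutes with $\chi(\cT_-)$ and $\tilde\chi(\cT_+)$. Restricting to the states without right movers, we see that it is a scalar. Hence the component of $x\Omega$ in $\ker P$ is a multiple of $\Omega$.

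Finally, apply Theorem \ref{thm:hsm} to $\bigvee_{I\subset\RR_+}\cC(I)|_\cK$.
\end{proof}

\section{Form Factors -- Construction of the Supercurrent}\label{sec:ff}

\subsection{The Minimal Form Factor and a Resultant}
For $s\in\CC\setminus(0,\infty)$ let
\[
 f(s)=\e^{-\gamma(-s)},\qquad\text{where}\quad
 \gamma(s)=\frac1\pi\int_0^\infty\frac{\log(1+st)}{1+t^2}\dd t .
\]
Further let $\nu(\theta)=-\log|\tanh(\theta/2)|$, and let $\nu_1$ be the convolution of $\nu$ with $(2\pi\cosh\theta)^{-1}$. The function $\nu_1$ is bounded. Substituting $t=\e^\theta$ gives
\begin{equation}\label{eq:nu1}
 |f(s\pm\ima0)|\,\e^{\gamma(s)}=\e^{\nu_1(\log s)}\qquad(s>0).
\end{equation}

\begin{lem}\label{lem:f}
We have $f(0)=1$, $f(\bar s)=\overline{f(s)}$ and
\begin{equation}\label{eq:f}
 f(s)f(-s)=\frac1{1-\ima s}\quad(s\in\CC_+),\qquad f(s+\ima0)=\varphi(s)f(s-\ima0)\quad(s>0).
\end{equation}
The function $|f(s)|(1+|s|)^{1/2}$ is bounded above and away from zero, and $s^nf^{(n)}(s)$ is bounded for each $n$.
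\end{lem}
\begin{proof}
The sum $\gamma(s)+\gamma(-s)$ is the Poisson integral at $\ima$ of the function $t\mapsto\log(1-st)$, which is analytic in $\CC_+$. This gives the first identity in \eqref{eq:f}, and the second follows by complex conjugation.

From $|1-|s|t|\leq|1-st|\leq1+|s|t$ and \eqref{eq:nu1} we get $1\leq|f(s)|\e^{\gamma(|s|)}\leq\e^{\sup\nu_1}$. Moreover $\gamma(s)-\frac12\log(1+s)$ is bounded on $\RR_+$. By \eqref{eq:f}, $f$ continues across $\RR_+$ from either side to a bounded function on a sector of angle $\pi/4$. Cauchy's estimates give the last claim.
\end{proof}

For $p\in\CC^r$ let $e_n(p)$ be the elementary symmetric polynomials, let $d_r=\lfloor(r-1)/2\rfloor$, and put
\[
 \Pi(p)=\prod_{i<i'}\frac{p_i-p_{i'}}{p_i+p_{i'}},\qquad
 N_p(z)=\prod_i(1+zp_i),\qquad O_p(w)=\sum_{n=0}^{d_r}e_{2n+1}(p)w^n .
\]
Thus $2zO_p(z^2)=N_p(z)-N_p(-z)$. For $r,l\geq1$ and $P\bar P\neq0$ write
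\[
 O_p(w)=P\prod_{\alpha=1}^{d_r}(1+x_\alpha w),\qquad O_q(w)=\bar P\prod_{\beta=1}^{d_l}(1+y_\beta w),
\]
and define
\begin{equation}\label{eq:R}
 R(p,q)=P^{d_l}\bar P^{d_r}\prod_{\alpha,\beta}(1+x_\alpha y_\beta)=\bar P^{d_r}\prod_\beta O_p(y_\beta).
\end{equation}
This is a resultant, so it is a polynomial in $p$ and $q$. For $r=0$ and odd $l$ we put $R(\emptyset,q)=\delta_{l,1}/q_1$. Adjoining $(t,-t)$ to $p$ multiplies $O_p(w)$ by $1-t^2w$. Hence, for even $r\geq0$ and odd $l$,
\begin{equation}\label{eq:rec}
\begin{split}
 R((t,-t,p),q)&=O_q(-t^2)R(p,q),\\
 R(p,(t,-t,q))&=O_p(-t^2)R(p,q).
\end{split}
\end{equation}
For $r=0$ this is checked directly, with $O_\emptyset=0$. We also note that $R(\lambda p,q/\lambda)=\lambda^{d_l-d_r}R(p,q)$ for all $\lambda\neq0$.

\subsection{The Supercurrent as a Quadratic Form}
Let $h\in C_c^\infty(\RR)$ be real. For even $r\geq0$ and odd $l$ put
\begin{equation}\label{eq:F}
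 F_{r,l}(p,q)=\frac{(-2\pi)^{-(r+l-1)/2}}{\ima\sqrt{2\pi}}\;\hat h(P)\,\Pi(p)\,\Pi(q)\,R(p,q)\prod_{i,j}f(p_iq_j).
\end{equation}
We take the boundary value from $\CC_+^{r+l}$. It is a continuous functional on $\mathscr S_0(\RR^{r+l})$. Indeed, $\Pi$ has a unique tempered boundary value from the tube $\{\im(p_i+p_{i'})>0\}$, and by Lemma \ref{lem:f} the other factors are multipliers of $\mathscr S_0$. So
\[
 W(h)=\sum_{r,l}\frac1{r!\,l!}\int F_{r,l}(p,q)\,\wick{\psi(p_1)\cdots\psi(p_r)\chi(q_1)\cdots\chi(q_l)}
\]
is an odd form on $\cD$, each matrix element being a finite sum. It is symmetric, because $\overline{F_{r,l}(-p,-q)}=(-1)^{(r+l-1)/2}F_{r,l}(p,q)$ and this is the sign of reversing $r+l$ Fermi fields.

\begin{prop}\label{prop:W}
If $\supp h\subset[a,b]$, then $W(h)$ graded-commutes with $\cP_R(a)$ and $\cP_L(b)$.
\end{prop}
\begin{proof}
We treat the right moving generators first. Fix $q\in(\RR\setminus\{0\})^l$. Let $K_r(p)$ be the expression \eqref{eq:F} without the factor $\Pi(q)$, as a meromorphic function on $(\CC\setminus\RR)^r$, and let
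\[
 X(q)=\sum_r\frac1{r!}\int K_r(p+\ima0)\,\wick{\psi(p_1)\cdots\psi(p_r)} .
\]
Then $W(h)$ is obtained by applying $\Pi(q+\ima0)/l!$ to $X(q)\,\wick{\chi(q_1)\cdots\chi(q_l)}$ and summing over $l$. Put
\[
 \varphi_+(p)=\prod_{q_j>0}\varphi(p|q_j|),\qquad \varphi_-(p)=\prod_{q_j<0}\varphi(p|q_j|).
\]
Moving $\tilde\psi(k)$ to the right past the creation operators among the $\chi(q_j)$ replaces $k$ by $\varphi_+k$. Moving it to the left past the annihilation operators replaces $k$ by $\varphi_-k$. The remaining left movers multiply $k$ by an inner function which preserves $\e^{\ima bp}\cT_+$. It is therefore enough to prove
\begin{align*}
 \text{(a)}&&\psi(k)X(q)&=X(q)\psi(k)&&\text{for }k\in\e^{\ima ap}\cT_-,\\
 \text{(b)}&&\psi(\varphi_+k)X(q)&=X(q)\psi(\varphi_-k)&&\text{for }k\in\e^{\ima bp}\cT_+ .
\end{align*}

By Wick's theorem the kernel of order $n$ of $\psi(k_+)X(q)-X(q)\psi(k_-)$ is
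\begin{multline}\label{eq:wick}
 \sum_{i=1}^n(-1)^{i-1}(k_+-k_-)(p_i)\,K_{n-1}(\check p_i)\\
 +\int_\RR\bigl(k_+(-z)1_{z>0}+k_-(-z)1_{z<0}\bigr)K_{n+1}(z+\ima0,p_1,\dots,p_n)\dd z ,
\end{multline}
where $\check p_i$ is $(p_1,\dots,p_n)$ with $p_i$ omitted. In both cases we show that \eqref{eq:wick} vanishes for distinct $p_1,\dots,p_n\in\CC_+$. This suffices by taking boundary values.

In case (a) the sum is absent. The integrand is analytic and rapidly decreasing in $\CC_+$, since the exponential growth of $k(-z)$ is cancelled by $\hat h$. So the integral vanishes.

In case (b) we use \eqref{eq:f}. It shows that $K_{n+1}(z+\ima0,\,\cdot\,)=\varphi_\pm(z)K_{n+1}(z-\ima0,\,\cdot\,)$ for $\pm z>0$. As $\varphi_\pm(-z)\varphi_\pm(z)=1$, the integral equals
\[
 \int_\RR k(-z)K_{n+1}(z-\ima0,p_1,\dots,p_n)\dd z .
\]
Now the integrand decreases rapidly in $\CC_-$ and has simple poles at $z=-p_i$. The residue of $\Pi(z,p_1,\dots,p_n)$ there is $(-1)^{i-1}(-2p_i)\Pi(\check p_i)$. By \eqref{eq:f} we have, for $t\in\CC_+$,
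\[
 \varphi_+(t)-\varphi_-(t)=\frac{N_q(\ima t)-N_q(-\ima t)}{\prod_j(1-\ima t|q_j|)}
 =2\ima t\,O_q(-t^2)\prod_jf(tq_j)f(-tq_j).
\]
Together with \eqref{eq:rec} this shows that the residue of $K_{n+1}$ at $z=-p_i$ is
\[
 \frac{(-1)^{i-1}}{2\pi\ima}\,(\varphi_+-\varphi_-)(p_i)\,K_{n-1}(\check p_i).
\]
Closing the contour in $\CC_-$, we see that the integral cancels the sum in \eqref{eq:wick}.

For the left moving generators we exchange $p$ and $q$ and put $a=b=0$. The factor $\hat h(P)$ is then a constant. Since $l$ is odd, \eqref{eq:wick} is now the kernel of an anticommutator. For $r=0$ the pole at $q_1=0$ is absorbed by the test function. The rest of the argument is unchanged.
\end{proof}

The term $r=0$ of $W(h)$ is $\hat h(0)\chi(k_0)$ with $k_0(q)=(\ima\sqrt{2\pi}\,q)^{-1}$. The forms $\chi(k_0)$ and $\tilde\chi(k_0)$ are not operators, but their difference is.

\begin{defi}
The \emph{supercharge} is $Q=\tilde\chi(k_0)-\chi(k_0)$. For a real function $g$ with $g'\in C_c^\infty(\RR)$ the \emph{supercurrent} is the form
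\[
 G(g)=W(g')-g(+\infty)\,\chi(k_0)+g(-\infty)\,\tilde\chi(k_0).
\]
\end{defi}

When the right movers have momenta $p$, the form $Q$ acts as $\chi((\varphi_p-1)k_0)$. The function $(\varphi_p(q)-1)/q$ is the sum of the mutually orthogonal functions $q^{-1}(\varphi(p_iq)-1)\prod_{i'<i}\varphi(p_{i'}q)$, which have squared norms $4\pi p_i$. Hence $Q$ is a self-adjoint operator and
\[
 Q^2=P,\qquad G(1)=Q .
\]

\begin{prop}\label{prop:G}
The form $G(g)$ is odd and symmetric, and
\[
 \Ad\e^{\ima uP}(G(g))=G(g(\,\cdot-u)),\qquad\Ad D(\lambda)(G(g))=\lambda^{1/2}G(g(\,\cdot\,/\lambda)).
\]
It graded-commutes with $\cP_R(a)$ if $g=0$ on $(-\infty,a]$, and with $\cP_L(b)$ if $g=0$ on $[b,\infty)$.
\end{prop}
\begin{proof}
Covariance follows from \eqref{eq:F} and the homogeneity of $R$. The form $\chi(k_0)$ anticommutes with $\psi$. It anticommutes with $\tilde\chi(k)$ for $k\in\cT_+$, because $\int k_0(-q)\varphi_p(q)k(q)\dd q=0$. So it graded-commutes with every $\cP_R(a)$. Likewise $\tilde\chi(k_0)$ graded-commutes with every $\cP_L(b)$. Now use Proposition \ref{prop:W}.
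\end{proof}

\subsection{Convergence on the Light Ray}
In $G(g)\Omega$ the terms with $r=0$ cancel. The other components are the $F_{r,l}$ with $h=g'$, at positive momenta. There is no smearing in $v$, so nothing damps large values of $\bar P$, and we need a bound with a definite rate of decay.

\begin{lem}\label{lem:Rbound}
For $r,l\geq1$ and positive $p_i,q_j$,
\[
 R(p,q)^2\prod_ip_i\prod_jq_j\leq\bar P^{(l-2d_l)-(r-2d_r)}\prod_i\min(1,\bar Pp_i)\prod_{i,j}\e^{2\gamma(p_iq_j)} .
\]
\end{lem}
\begin{proof}
We have $sO_q(-s^2)=\im N_q(\ima s)$, and the argument $\sum_j\arctan(sq_j)$ of $N_q(\ima s)$ increases from $0$ to $l\pi/2$ as $s$ runs through $\RR_+$. So $O_q$ has $d_l$ negative zeros, that is, all $y_\beta$ are positive. Since $e_{n+1}\leq e_1e_n$,
\begin{equation}\label{eq:ON}
 0<t\,O_q(t^2)\leq\min(1,\bar Pt)\,N_q(t)\qquad(t>0).
\end{equation}
Put $t=p_i\tau$, take logarithms and average with the probability measure $2\dd\tau/(\pi(1+\tau^2))$ on $\RR_+$. The average of $\log\tau$ is $0$, and that of $\log(1+x^2\tau^2)$ is $2\log(1+x)$. We obtain
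\[
 \bar Pp_i\prod_\beta(1+\sqrt{y_\beta}\,p_i)^2\leq\min(1,\bar Pp_i)\prod_j\e^{2\gamma(p_iq_j)} .
\]
Next, \eqref{eq:R} and the analogue of \eqref{eq:ON} for $p$ give
\[
 R(p,q)^2\prod_\beta y_\beta\leq\bar P^{2d_r}\prod_{i,\beta}(1+\sqrt{y_\beta}\,p_i)^2 .
\]
Finally $\prod_\beta y_\beta=e_{2d_l+1}(q)/\bar P\geq\bar P^{2d_l-l}\prod_jq_j$. The three inequalities together give the claim.
\end{proof}

\begin{lem}\label{lem:stab}
For positive $p_i,q_j$,
\[
 \Pi(p)^2\,\Pi(q)^2\prod_{i,j}\e^{2\nu_1(\log p_iq_j)}\leq(1+\sqrt2)^{r+l}.
\]
\end{lem}
\begin{proof}
For $0\leq\epsilon<\pi/2$ the function $\frac12\log\frac{\cosh\theta+\cos\epsilon}{\cosh\theta-\cos\epsilon}$ decreases with $\epsilon$ and has the Fourier transform
\[
 \frac{\pi\sinh((\pi/2-\epsilon)\xi)}{\xi\cosh(\pi\xi/2)} .
\]
For $\epsilon=0$ it is $\nu$. Let $\nu_0$ be the function with $\epsilon=\pi/4$, so that $\nu_0\leq\nu$ and $\nu_0(0)=\log(1+\sqrt2)$. We have
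\[
 \hat\nu_0(\xi)=\frac{\pi\sinh(\pi\xi/4)}{\xi\cosh(\pi\xi/2)}\geq\frac{\pi\tanh(\pi\xi/2)}{2\xi\cosh(\pi\xi/2)}=\hat\nu_1(\xi)\geq0 .
\]
Put $\rho(\xi)=\sum_ip_i^{\ima\xi}$ and $\sigma(\xi)=\sum_jq_j^{-\ima\xi}$. In $\Pi(p)^2=\exp(-\sum_{i\neq i'}\nu(\log(p_i/p_{i'})))$ we replace $\nu$ by $\nu_0$, and we do the same for $q$. The logarithm of the left-hand side of the claim is then at most
\[
 (r+l)\nu_0(0)-\frac1{2\pi}\int\Bigl(\hat\nu_0\,(|\rho|^2+|\sigma|^2)-2\hat\nu_1\re(\rho\overline\sigma)\Bigr)\dd\xi ,
\]
and the integrand is non-negative.
\end{proof}

\begin{prop}\label{prop:conv}
The number
\begin{equation}\label{eq:c}
 c:=12\pi^2\sum_{\substack{r\geq2\text{ even}\\l\text{ odd}}}\frac{(2\pi)^{-r-l}}{r!\,l!}
 \int_{P\leq1}\Pi(p)^2\Pi(q)^2R(p,q)^2\prod_{i,j}|f(p_iq_j)|^2\dd p\dd q ,
\end{equation}
where the integral is over positive momenta, is finite and positive. We have $G(g)\Omega\in\Hil$ and
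\begin{equation}\label{eq:norm}
 \|G(g)\Omega\|^2=\frac c{12\pi^2}\int_0^\infty|\widehat{g'}(P)|^2\dd P=\frac c{12\pi}\|g'\|_2^2 .
\end{equation}
\end{prop}
\begin{proof}
Let $r$ be even and $l$ odd. In Lemma \ref{lem:Rbound} the power of $\bar P$ is then $\bar P^{-1}$. With $p$ and $q$ exchanged, the lemma gives the factor $P\prod_j\min(1,Pq_j)$ instead of $\bar P^{-1}\prod_i\min(1,\bar Pp_i)$. We take the geometric mean of the two bounds with weights $0.9$ and $0.1$, and use \eqref{eq:nu1} and Lemma \ref{lem:stab}. For $P\leq1$ the integrand of \eqref{eq:c}, including $(2\pi)^{-r-l}$ and taken with respect to $\prod\mathrm dp_i/p_i\prod\mathrm dq_j/q_j$, is at most
\[
 \zeta^{r+l}\,\bar P^{-0.9}\prod_i\min(1,\bar Pp_i)^{0.9}\prod_j\min(1,q_j)^{0.1},\qquad\zeta=\frac{1+\sqrt2}{2\pi}.
\]
Divide the domain into the regions $\e^{n-1}<\bar P\leq\e^n$ for $n\geq1$, and $\bar P\leq1$ for $n=0$. In the $n$-th region we have $p_i\leq1$ and $q_j\leq\e^n$, and the above is at most
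\[
 \zeta^{r+l}\,\e^{-0.9(n-1)}\prod_i\min(1,\e^np_i)^{0.9}\prod_j\min(1,q_j)^{0.1}.
\]
For $n=0$ we have used $r\geq1$. Each $p_i$ integrates to $n+10/9$ and each $q_j$ to $n+10$. Summing over $r$ and $l$, the contribution of the region is bounded by a constant times $\e^{-(0.9-2\zeta)n}$. Since $2\zeta<0.77$, the sum over $n$ converges. Positivity is clear from the term $(r,l)=(2,1)$.

By homogeneity, replacing $P\leq1$ by $P\leq\Lambda$ multiplies each integral in \eqref{eq:c} by $\Lambda$. This gives \eqref{eq:norm}.
\end{proof}

\section{Conformal Field Theory -- Identification of the Light Ray Net}\label{sec:cft}

\subsection{Energy Bounds}
So far we control $G(g)$ only on the vacuum. We now use locality and the supercharge to control it on all states, without any further summation of form factors.

Fix $b\in\RR$ and let $\eta=X\Omega$ with a homogeneous $X\in\cP_L(b)$. If $g=0$ on $[b,\infty)$, then $G(g)\eta=\pm XG(g)\Omega\in\Hil$. Adding a multiple of $G(1)=Q$, we see that $G(g)\eta\in\Hil$ whenever $g$ is constant on $[b,\infty)$.

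\begin{lem}\label{lem:anti}
Let $a\leq b$. Suppose that $g_1=0$ on $[a,\infty)$, that $g_2=0$ on $(-\infty,a]$, and that $g_2$ is constant on $[b,\infty)$. Then $\re\langle G(g_1)\eta,G(g_2)\eta\rangle=0$.
\end{lem}
\begin{proof}
The odd symmetric form $A=X^*G(g_2)X$ graded-commutes with $\cP_R(a)$, and $A\Omega\in\Hil$. By Lemma \ref{lem:form} and Proposition \ref{prop:wedge}, $A\Omega=\lim x_n\Omega$ with odd self-adjoint $x_n\in\M_L(a)$. Likewise $G(g_1)\Omega=\lim y_n\Omega$ with odd self-adjoint $y_n\in\M_R(a)$. As $x_n$ and $y_n$ anticommute, $\re\langle G(g_1)\Omega,A\Omega\rangle=0$. Up to a sign this is the claim.
\end{proof}

\begin{lem}\label{lem:ope}
For real $g_1,g_2\in C_c^\infty(-\infty,b)$,
\begin{equation}\label{eq:ope}
 \re\langle G(g_1)\eta,G(g_2)\eta\rangle=\re\langle Q\eta,G(g_1g_2)\eta\rangle+\frac c{12\pi}\|\eta\|^2\int g_1'g_2' .
\end{equation}
\end{lem}
\begin{proof}
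Let $Y=X^*X-\|\eta\|^2$ and $B(g_1,g_2)=\re\langle G(g_1)\Omega,YG(g_2)\Omega\rangle$. By \eqref{eq:norm}, $B$ is the left-hand side of \eqref{eq:ope} minus the last term on the right. It is a symmetric distribution $B(u,u')$ on $(-\infty,b)^2$, and by Lemma \ref{lem:anti} it is supported on the diagonal.

We claim that $(u-u')^2B=0$. Choose $\vartheta\in C_c^\infty(-1,1)$ whose integer translates sum to $1$. For $0<\lambda\leq1$ put $u_n=\lambda n$, and multiply the test function $(u-u')^2g_1(u)g_2(u')$ by
\[
 1=\sum_{n,n'}\vartheta\Bigl(\frac{u-u_n}\lambda\Bigr)\vartheta\Bigl(\frac{u'-u_{n'}}\lambda\Bigr).
\]
Only the terms with $|n-n'|\leq2$ contribute. After expanding $((u-u_n)-(u'-u_n))^2$, we are left with $O(1/\lambda)$ test functions of the form
\[
 \lambda^2\,\alpha\Bigl(\frac{u-u_n}\lambda\Bigr)\beta\Bigl(\frac{u'-u_n}\lambda\Bigr).
\]
Here $\alpha,\beta$ stay in a fixed bounded subset of $C_c^\infty(-3,3)$, and for small $\lambda$ the $u_n$ stay in a fixed compact subset of $(-\infty,b)$. By Proposition \ref{prop:G}, the value of $B$ on such a function is
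\[
 \lambda\re\langle G(\alpha)\Omega,\,U^*YU\,G(\beta)\Omega\rangle,\qquad U=\e^{\ima u_nP}D(\lambda).
\]
The operators $U^*YU$ lie in $\M_L(0)$ and have norm $\|Y\|$. Since $\omega(Y)=0$, the vectors $U^*YU\Omega=D(\lambda)^*\e^{-\ima u_nP}Y\Omega$ tend weakly to $0$ as $\lambda\to0$, uniformly in $u_n$. As $\Omega$ is cyclic for $\M_L(0)'$, the same holds for the operators $U^*YU$. By \eqref{eq:norm} the vectors $G(\alpha)\Omega$ and $G(\beta)\Omega$ range over a precompact set. So each term is $o(\lambda)$, uniformly, and the claim follows.

Thus $B$ is a combination of $\delta(u-u')$ and $\delta'(u-u')$ with coefficients depending on $u+u'$. The second term is excluded by symmetry. Hence $B(g_1,g_2)=\Theta(g_1g_2)$ for a distribution $\Theta$. To find $\Theta(g)$, choose $g_0\in C_c^\infty(-\infty,b)$ equal to $1$ on an interval containing $\supp g$. Then $\Theta(g)=\re\langle G(g_0)\eta,G(g)\eta\rangle$. By Lemma \ref{lem:anti}, applied to the left and the right part of $1-g_0$, we may replace $G(g_0)$ by $G(1)=Q$.
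\end{proof}

Even and odd vectors do not mix in \eqref{eq:ope}, so it holds for all $\eta\in\cP_L(b)\Omega$.

\begin{prop}\label{prop:bound}
For real $g\in C_c^\infty(-\infty,b)$, the operator $G(g)$ on $\cP_L(b)\Omega$ extends to a symmetric operator on $\operatorname{Dom}P^{1/2}$, which does not depend on $b$ and satisfies
\begin{equation}\label{eq:bound}
 \|G(g)\eta\|^2\leq4\|g\|_\infty^2\,\|P^{1/2}\eta\|^2+\frac c{6\pi}\|g'\|_2^2\,\|\eta\|^2 .
\end{equation}
It preserves $C^\infty(P)$, and $[P,G(g)]=\ima G(g')$. If $\supp g\subset(a,b)$, then on $C^\infty(P)$ it graded-commutes with $\cP_R(a)$ and $\cP_L(b)$.
\end{prop}
\begin{proof}
By homogeneity we may assume $\|g\|_\infty=1/2$. Put $k=1-\sqrt{1-g^2}$, so that $g^2+k^2-2k=0$ and $|k'|\leq|g'|$. For $\eta\in\cP_L(b)\Omega$, \eqref{eq:ope} gives
\[
 \|G(g)\eta\|^2+\|(Q-G(k))\eta\|^2=\|Q\eta\|^2+\frac c{12\pi}\bigl(\|g'\|_2^2+\|k'\|_2^2\bigr)\|\eta\|^2 .
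\]
This proves \eqref{eq:bound} on a core for $P$. The cores decrease with $b$, so the extension does not depend on $b$. Differentiating the translation covariance gives the statements about $P$.

On $\cP_R(a)\Omega$ the form $G(g)$ is also an operator. It agrees there with the extension, as one sees by pairing with $\cP_L(b)\Omega$. The commutation relations therefore hold on the cores $\cP_R(a)\Omega$ and $\cP_L(b)\Omega$, respectively, and they extend by continuity.
\end{proof}

From now on $G(g)$ denotes this operator, extended linearly to $g\in\CC1\oplus C_c^\infty(\RR)$ by $G(1)=Q$.

\subsection{The Neveu--Schwarz Relations}
\begin{defi}
The \emph{stress-energy tensor} is $T(g)=\frac12\{Q,G(g)\}$ on $C^\infty(P)$.
\end{defi}

Note that $T(1)=P$.

\begin{prop}\label{prop:NS}
On $C^\infty(P)$ we have
\begin{align}
 \{G(g),G(h)\}&=2T(gh)+\frac c{6\pi}\int g'h',\label{eq:GG}\\
 [T(g),G(h)]&=\ima G(gh'-\tfrac12g'h),\label{eq:TG}\\
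 [T(g),T(h)]&=\ima T(gh'-g'h)+\frac{\ima c}{24\pi}\int g'''h .\label{eq:TT}
\end{align}
The vacuum expectation values of $G$ and $T$ are the boundary values of the correlation functions of $V^c$. For real $g\in C_c^\infty(I)$ the operator $T(g)$ is essentially self-adjoint on every core for $P$, and its closure is affiliated with $\cC(I)$.
\end{prop}
\begin{proof}
Equation \eqref{eq:GG} is \eqref{eq:ope}, polarized and extended by continuity.

Let $\delta(g,h)$ be the difference of the two sides of \eqref{eq:TG}. Then $\delta(1,h)=0$. The Jacobi identity for three supercurrents gives
\[
 \delta(gh,k)+\delta(hk,g)+\delta(kg,h)=0,
\]
since $gh'-\frac12g'h$ satisfies the same identity. Putting first two and then one of the arguments equal to $1$ shows that $\delta$ is antisymmetric. Hence $\delta(g,hk)=\delta(gh,k)+\delta(gk,h)$. For compactly supported $g$, this rule shows that $\delta(g,h)$ depends only on $h$ near $\supp g$. It also shows that $\delta(g,h)=\Lambda(gh')$, where $\Lambda(k)=\delta(k,u)$ and $u$ is the coordinate function. This holds first for polynomial $h$ and then for all $h$ by continuity.

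By antisymmetry $\Lambda$ vanishes on derivatives, so $\Lambda(k)=\Lambda_0\int k$ for a fixed operator $\Lambda_0$. Covariance gives $D(\lambda)\Lambda_0\Omega=\lambda^{3/2}\Lambda_0\Omega$, so $\Lambda_0\Omega=0$. As $\Lambda_0$ graded-commutes with some $\cP_L(b)$ and has a densely defined adjoint, it vanishes. This proves \eqref{eq:TG}. Equation \eqref{eq:TT} follows from it and the definition of $T(h)$.

By \eqref{eq:bound} the fields and the relations extend to functions with all derivatives in $L^2$. This class is stable under splitting into positive and negative frequencies. Moreover $G(g)\Omega=T(g)\Omega=0$ if $\hat g$ vanishes on $\RR_+$. As in the L\"uscher--Mack theorem \cite{Ma}, we can therefore reduce the number of fields in a vacuum expectation value by commuting the negative frequency part of the first field to the right. This recursion determines all vacuum expectation values, and it is the Ward identity of $V^c$.

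By \eqref{eq:bound} and interpolation, $\|T(g)\eta\|\leq C\|(1+P)\eta\|$. The constant depends only on the suprema of $g,g'$ and the $L^2$-norms of $g',g''$. Also $[P,T(g)]=\ima T(g')$ is bounded as a form by a multiple of $1+P$. Nelson's commutator theorem \cite[Theorem X.37]{RS} gives essential self-adjointness. Finally, take $h\in C_c^\infty(I)$ with $gh=g$ in \eqref{eq:GG}. For $I=(a,b)$ this shows that $T(g)$ commutes with $\cP_R(a)$ and $\cP_L(b)$ on the invariant core $C^\infty(P)$.
\end{proof}

\begin{rmk}
Equation \eqref{eq:GG} gives $T(g^2)\geq-\frac c{12\pi}\|g'\|_2^2$, which is the quantum energy inequality of Fewster and Hollands \cite{FH}.
\end{rmk}

\subsection{The Central Charge}
We do not attempt to sum the series \eqref{eq:c}. Instead we show that the particle structure leaves room for only two of the three fields that correspond to \eqref{eq:v}.

\begin{defi}
An \emph{even field of spin} $s$ is a form $\Phi$ on $C^\infty(P)$ with the following properties.
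\begin{itemize}
\item $(1+P)^{-n}\Phi(1+P)^{-n}$ is bounded for some $n$.
\item $\Phi$ preserves the parities of $r$ and of $l$.
\item $\Phi$ commutes with $\cP_R(-\epsilon)$ and $\cP_L(\epsilon)$ for all $\epsilon>0$.
\item $D(\lambda)\Phi D(\lambda)^*=\lambda^s\Phi$.
\end{itemize}
\end{defi}

The functional $\Phi\Omega$ has components $\Phi_{r,l}$ with $(1+P)^{-n}\Phi_{r,l}\in L^2$. They vanish unless $r$ and $l$ are even. We put $\Phi_{r,l}=0$ if an index is negative.

\begin{lem}\label{lem:lowest}
Suppose that $\Phi_{r,l}\neq0$ and $\Phi_{r-2,l}=\Phi_{r,l-2}=0$. Then
\[
 \Phi_{r,l}(p,q)=E(p,q)\prod_{i,j}f(p_iq_j+\ima0),
\]
where $E$ is a polynomial of degree at most $r/2-1$ in each $q_j$. Moreover
\[
 l\leq r/2\qquad\text{and}\qquad s\geq\tfrac12(r^2-rl+l^2).
\]
\end{lem}
\begin{proof}
Let $r\geq1$, let $Z\subset\RR_+^{r-1+l}$ be compact, and write $h^-(p)=h(-p)$. Let $w(h)$ and $\tilde w(h)$ be the $(r-1,l)$-components of $[\psi(h^-),\Phi]\Omega$ and $[\tilde\psi(h^-),\Phi]\Omega$, restricted to $Z$. These are $L^2(Z)$-valued distributions, bounded by a multiple of $\|(1+|p|)^nh\|_2$.

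The creation parts of $\psi$ and $\tilde\psi$ do not contribute when they act on $\Phi\Omega$, because $\Phi_{r-2,l}=0$. Also $\tilde\psi(h^-)\Omega=\psi(h^-)\Omega$. Hence
\begin{equation}\label{eq:jump}
 w(z)=\Phi_{r,l}(z,\,\cdot\,)=\varphi_q(z)\tilde w(z)\quad(z>0),\qquad w(z)=\tilde w(z)\quad(z<0).
\end{equation}

Letting $\epsilon\to0$ in the commutation property, we see that $w$ annihilates $(p+\ima)^{-n}H^2_+$ and $\tilde w$ annihilates $(p-\ima)^{-n}H^2_-$. So $w$ is the boundary value of the analytic function
\[
 \CC_+\ni z\longmapsto\frac{(z+\ima)^n}{2\pi\ima}\,w\bigl((p+\ima)^{-n}(p-z)^{-1}\bigr),
\]
whose norm is at most $C(1+|z|)^n|\im z|^{-1/2}$. In the same way $\tilde w$ is the boundary value of a function on $\CC_-$ with the same bound.

Divide both functions by $\prod_jf(zq_j)$. By \eqref{eq:f} and \eqref{eq:jump} the boundary values of the quotients agree on $\RR\setminus\{0\}$. So they define one analytic function on $\CC\setminus\{0\}$, which by Lemma \ref{lem:f} is bounded by $C(1+|z|)^{n+l/2}|\im z|^{-1/2}$. The mean value over the disc with centre $z$ and radius $|z|/2$ improves $|\im z|^{-1/2}$ to $|z|^{-1/2}$. Hence the singularity at $0$ is removable, and the function is a polynomial of degree at most $n+(l-1)/2$.

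For $l\geq1$ the same argument applies to the variable $q_1$, with $\chi$ in place of $\psi$. Now we may take $n=0$, because $P$ is bounded on $Z$ and vanishes on $\chi(h)\Omega$. The degree in $q_1$ is therefore at most $(r-1)/2$, and so at most $r/2-1$ because $r$ is even.

Thus $E$ is a polynomial of bounded degree in each variable separately, and hence a polynomial. It is antisymmetric in $p$ and in $q$. So each of its monomials has distinct exponents in the $p_i$, and distinct exponents from $\{0,\dots,r/2-1\}$ in the $q_j$. This gives $l\leq r/2$. Covariance under $D(\lambda)$ gives, for each monomial,
\[
 s=\frac{r-l}2+\deg_p-\deg_q\geq\frac{r-l}2+\frac{r(r-1)}2-\sum_{j=1}^l\Bigl(\frac r2-j\Bigr)=\frac{r^2-rl+l^2}2.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:c}
We have $c=7/10$.
\end{prop}
\begin{proof}
We first construct three even fields of spin 4. Let $M(u,u')$ be either $(u-u')^4T(u)T(u')$ or $(u-u')^3G(u)G(u')$, and let $E_\Lambda$ be the spectral projection of $P$ for $[0,\Lambda]$. By \eqref{eq:GG} and \eqref{eq:TT} the two fields in $M$ can be interchanged, up to a sign. Since $P\geq0$, the two orderings show that the Fourier transform of the tempered distribution $E_\Lambda M(u,u')E_\Lambda$ is supported in $[-\Lambda,\Lambda]^2$. So it is a smooth function with polynomially bounded derivatives.

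By dilation covariance this function is unitarily equivalent to $E_1M(\Lambda u,\Lambda u')E_1$. On compact sets each of its derivatives therefore grows at most polynomially in $\Lambda$. It follows that $M$ is smooth as a form on $C^\infty(P)$, and that its derivatives at $(0,0)$ satisfy polynomial energy bounds. They commute with $\cP_R(-\epsilon)$ and $\cP_L(\epsilon)$, because $M(u,u')$ does for $|u|,|u'|<\epsilon$.

Let $\Phi^1$ and $\Phi^2$ be the forms $\partial_u^4M(0,0)$ for the two choices of $M$. Similarly let $\Phi^3=T''(0)$. These are even fields of spin 4. By Proposition \ref{prop:NS}, their correlation functions with $G$ are, up to non-zero constants, those of the vectors $v_1,v_2,v_3\in V^c$ of \eqref{eq:v}.

Now let $\Phi$ be any even field of spin 4. Covariance gives $\Phi_{0,0}=0$. By Lemma \ref{lem:lowest}, $\Phi_{2,0}$ is an antisymmetric polynomial in $p_1,p_2$, and it is homogeneous of degree 3. These polynomials form a space of dimension two. So there is a non-trivial linear combination $\Phi$ of the $\Phi^i$ with $\Phi_{2,0}=0$.

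Suppose that $\Phi\Omega\neq0$, and choose $\Phi_{r,l}\neq0$ with minimal $r+l$. For $r\leq2$ the conditions $l\leq r/2$ and $l$ even force $l=0$, and these components vanish. For $r\geq4$ we get $4\geq\frac12(r^2-rl+l^2)\geq\frac38r^2\geq6$, which is absurd. Hence $\Phi\Omega=0$.

All correlation functions of the corresponding combination of $v_1,v_2,v_3$ with supercurrents therefore vanish. As $G$ generates $V^c$, this combination lies in the radical of the invariant form. So the determinant \eqref{eq:gram} is zero. Since $c>0$, we conclude that $c=7/10$.
\end{proof}

\subsection{The Net}
It remains to show that there are no further observables on the light ray.

\begin{lem}\label{lem:total}
Let $g\in C_c^\infty(\RR)$ be real and equal to $1$ near $0$, and let $g_n=g(\,\cdot\,/n)$. Then $T(g_n)\Omega\to0$ in norm, and $T(g_n)\eta\to P\eta$ weakly for all $\eta\in C^\infty(P)$.
\end{lem}
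\begin{proof}
The first claim follows from covariance, which gives $\|T(g_n)\Omega\|=\|T(g)\Omega\|/n$.

Write $1=\theta_-+\theta_+$ with smooth $\theta_\pm$, where $\theta_-=0$ on $[1,\infty)$ and $\theta_+=0$ on $(-\infty,-1]$. By \eqref{eq:norm}, $G(\theta_\pm g_n)\Omega\to G(\theta_\pm)\Omega$. Let $\eta\in\cP_L(2)\Omega$ and $\eta'\in\cP_R(-2)\Omega$. Then Proposition \ref{prop:G} gives
\[
 \langle\eta',G(g_n)\eta\rangle=\langle\eta',G(\theta_-g_n)\eta\rangle+\langle G(\theta_+g_n)\eta',\eta\rangle\longrightarrow\langle\eta',G(1)\eta\rangle .
\]
The bound \eqref{eq:bound} is uniform in $n$, so $G(g_n)\eta\to Q\eta$ weakly for all $\eta\in\operatorname{Dom}P^{1/2}$. Hence $\langle\eta',T(g_n)\eta\rangle\to\langle\eta',Q^2\eta\rangle$ for $\eta,\eta'\in C^\infty(P)$. The vectors $T(g_n)\eta$ are bounded, by the estimate in the proof of Proposition \ref{prop:NS}.
\end{proof}

We can now state the main result.

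\begin{thm}\label{thm:main}
For every bounded interval $I$ the algebra $\cC(I)$ is generated by the unitaries $\e^{\ima T(g)}$ with real $g\in C_c^\infty(I)$. On $\cK$ the net $\cC$ is unitarily equivalent to the restriction of $\Vir_{7/10}$ to the real line.
\end{thm}
\begin{proof}
Let $\cV(I)\subset\cC(I)$ be generated by these unitaries. Let $e$ be the projection onto the closure $\cK_0$ of the space generated from $\Omega$ by the $T(g)$. That space is translation invariant, so it is a core for $P$ on $\cK_0$. By Nelson's theorem $\cK_0$ reduces the closures of the $T(g)$. By Propositions \ref{prop:NS} and \ref{prop:c}, $\cV$ acts on $\cK_0$ as $\Vir_{7/10}$, and in particular $\cK_0\subset\cK$. Since $\Omega$ is separating for $\cC(I)$, the restrictions of $\cV(I)$ to $\cK$ and to $\cK_0$ are faithful. From now on we work on $\cK$.

We show that $\cV$ is a conformal subnet of the net $\hat\cC$ of Lemma \ref{lem:ray}. Let $x\in\hat\cC(I)$. Then $exe$ commutes with $\cV(J)e$ for all bounded $J$ disjoint from $I$. By strong additivity and Haag duality of $\Vir_{7/10}$, it lies in $\cV(I)e$. This defines an $\omega$-preserving conditional expectation from $\hat\cC(I)$ onto $\cV(I)$. By Takesaki's theorem $e$ commutes with the modular group of $\hat\cC(I)$. These modular groups generate the action of the M\"obius group. So $I\mapsto\hat\cC(I)\cap\{e\}'$ is a covariant subnet, and on bounded intervals it equals $\cV$.

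Next we show that this subnet is irreducible. Let $x\in\hat\cC(I)\cap\cV(I)'$. By locality and strong additivity, $x$ commutes with $\cV(J)$ for every bounded $J$. For $\eta\in C^\infty(P)\cap\cK$, Lemma \ref{lem:total} gives
\[
 \langle P\eta,x\Omega\rangle=\lim_n\langle T(g_n)\eta,x\Omega\rangle=\lim_n\langle\eta,xT(g_n)\Omega\rangle=0 .
\]
So $x\Omega\in\cK\cap\ker P=\CC\Omega$, and $x$ is a scalar.

Theorem \ref{thm:KL} now gives $\hat\cC=\cV$. Hence $\cK=\cK_0$ and $\cC(I)=\cV(I)$.
\end{proof}

The two central charges are both visible in one two-point function. The components of $T(g)\Omega$ are $\hat g(P)$ times functions which are homogeneous under boosts. So the joint spectral measure of $P$ and the squared mass $M^2=P\bar P$ in this vector has the form
\[
 \frac1{48\pi^2}\,P^3\,|\hat g(P)|^2\dd P\dd\mu(M^2).
\]
The total weight of $\mu$ is the central charge at short distances, and its atom at $0$ is the central charge at large distances. The following is therefore the $c$-theorem sum rule \cite{Ca} of the model, which was tested numerically in \cite{DMS}.

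\begin{cor}\label{cor:sumrule}
We have $\mu(\{0\})=\frac12$ and $\mu((0,\infty))=\frac15$.
\end{cor}
\begin{proof}
Since $T(g)\Omega=\frac12QG(g)\Omega$ and $Q^2=P$, \eqref{eq:norm} shows that the total weight of $\mu$ is $c=7/10$.

The atom at $0$ comes from the components with $l=0$. They arise when $Q$ annihilates the left mover in $F_{r,1}$, where $R(p,q)=q^{r/2-1}$. Put $\Xi(z)=z^{r/2-1}\prod_if(p_iz)$. By \eqref{eq:f},
\[
 (T(g)\Omega)_{r,0}=\frac{(-2\pi)^{-r/2}}{4\pi}\,\widehat{g'}(P)\,\Pi(p)\int_0^\infty\bigl(\Xi(q-\ima0)-\Xi(q+\ima0)\bigr)\frac{\mathrm dq}q .
\]
By Lemma \ref{lem:f}, $\Xi(z)=O(1/|z|)$ at infinity. So the integral equals $-2\pi\ima\,\Xi(0)=-2\pi\ima\,\delta_{r,2}$. The only non-zero component is thus
\begin{equation}\label{eq:T2}
 (T(g)\Omega)_{2,0}=\frac{p_1-p_2}{4\pi}\,\hat g(p_1+p_2).
\end{equation}
Its contribution to $\|T(g)\Omega\|^2$ is $\frac1{96\pi^2}\int_0^\infty P^3|\hat g(P)|^2\dd P$, so $\mu(\{0\})=1/2$.
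\end{proof}

\section{The Semigroup of the Tricritical Ising Net -- Massive Models}\label{sec:semigroup}

\subsection{Semigroup Elements}
Theorem \ref{thm:main} places the vacuum space of $\Vir_{7/10}$ inside a Fock space. This makes second quantization available, although the net is not a second quantization net. For $\phi\in\cS$ let $V_\phi$ be the unitary which multiplies $\eta_{r,l}$ by $\prod_i\phi(p_i)$.

\begin{lem}\label{lem:inv}
The space $\cK$ is invariant under every bounded symmetric Borel function of the right moving momenta.
\end{lem}
\begin{proof}
For odd $n$ let $I_n=\sum_ip_i^n$, so that $0\leq I_n\leq P^n$. This operator commutes with $S$ and $\chi$, and $[I_n,\psi(h)]=\psi(p^nh)$. Hence the commutator with $I_n$ preserves $\cP_R(a)$ and $\cP_L(b)$.

Let $x=x^*\in\cC(a,b)$ with $x\Omega\in C^\infty(P)$. Then $\ima[I_n,x]$ is an even symmetric form on $\cD$ which commutes with $\cP_R(a)$ and $\cP_L(b)$. By Lemma \ref{lem:form}, $I_nx\Omega\in\cK$. These vectors $x\Omega$, for varying $a$ and $b$, span a dense translation invariant subspace of $\cK$, which is therefore a core for $P^n$ on $\cK$. So $I_n$ preserves $E_\Lambda\cK$ for every $\Lambda$, and the projection onto $\cK$ commutes with the spectral projections of $I_n$.

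The numbers $I_1,I_3,\dots$ are the moments of the measure $\sum_ip_i\delta_{p_i^2}$. So they determine the momenta up to order, and every symmetric Borel function of the momenta is a Borel function of the $I_n$.
\end{proof}

\begin{thm}\label{thm:LW}
The map $\phi\mapsto V_\phi|_\cK$ is a homomorphism from $\cS$ to $\cE(\Vir_{7/10})$. Two functions have the same image if and only if they agree up to a sign.
\end{thm}
\begin{proof}
The unitary $V_\phi$ fixes $\Omega$, commutes with $P$, $S$ and $\chi$, and preserves $\cK$ by Lemma \ref{lem:inv}. It maps $\tilde\psi(h)$ to $\tilde\psi(\phi h)$, so $V_\phi\M_L(0)V_\phi^*\subset\M_L(0)$. For $I\subset\RR_+$ the algebra $V_\phi\cC(I)V_\phi^*$ is therefore even and commutes with $\cC(J)$ for all $J\subset\RR_-$. By Theorem \ref{thm:main} and Haag duality, its restriction to $\cK$ lies in $\Vir_{7/10}(0,\infty)$.

If two functions $\phi,\phi'$ have the same image, then \eqref{eq:T2} shows that $\phi(p_1)\phi(p_2)=\phi'(p_1)\phi'(p_2)$ almost everywhere. Hence $\phi=\pm\phi'$. Conversely $V_{-1}=1$ on $\cK$, because $T$ preserves the parity of $r$.
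\end{proof}

No regularity of $\phi$ at $p=0$ is required. By \cite{LW}, each of these elements also defines a boundary net on the Minkowski half-plane.

\subsection{A Massive Net}
Fix $m>0$ and let $\tilde P=\sum_im^2/p_i$ on $\cK$. For $t\geq0$ the function $\e^{-\ima tm^2/p}$ lies in $\cS$. So $\e^{-\ima t\tilde P}$ is a one-parameter semigroup in $\cE(\Vir_{7/10})$ with negative generator. Following \cite{Bo,BT2}, we put
\[
 \N(u,v)=\Ad\e^{\ima(uP+v\tilde P)}\bigl(\Vir_{7/10}(0,\infty)\bigr).
\]
To the double cone $O=(u_0,u_1)\times(v_0,v_1)$ we assign the algebra
\[
 \A_m(O)=\N(u_0,v_1)\cap\N(u_1,v_0)'.
\]

\begin{cor}\label{cor:massive}
The net $\A_m$ is a local, Poincar\'e covariant net with positive energy on two-dimensional Minkowski space. Its vacuum is unique and cyclic for every double cone, its mass spectrum is $\{0\}\cup[2m,\infty)$, and its light ray net is $\Vir_{7/10}$.
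\end{cor}
\begin{proof}
By Theorem \ref{thm:LW}, $\N(u,v)$ decreases with $u$ and increases with $v$. This gives isotony and locality. The boosts $D(\lambda)$ preserve $\N(0,0)$ and scale $P$ and $\tilde P$ inversely, which gives covariance.

By strong additivity, $\N(a,0)\cap\N(b,0)'=\Vir_{7/10}(a,b)$. So $\A_m(O)$ contains $\Ad\e^{\ima v\tilde P}(\Vir_{7/10}(u_0,u_1))$ for $v_0\leq v\leq v_1$, and $\Omega$ is cyclic for it.

On $\cK\ominus\CC\Omega$ the number $r$ is even, and it is non-zero by Lemma \ref{lem:ray}. Hence $P\tilde P\geq r^2m^2\geq4m^2$ there. By \eqref{eq:T2} all values from $4m^2$ on belong to the spectrum.
\end{proof}

\section{Conclusions and Outlook}
We have shown that a single Blaschke factor in the scattering of two Ising nets produces the tricritical Ising net on every light ray. The value $7/10$ was not put in. It is forced by a null vector of weight 4, which exists because a pair of particles can carry only two independent even fields of spin 4, and more particles carry none. In the other direction, the scattering data provide the tricritical Ising net with a copy of the semigroup of inner functions, up to a sign, and with a massive extension. For this net, this answers the questions from \cite{Bi} recalled in the introduction.

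Our results concern the chiral part of the theory at short distances. We have not constructed the non-chiral fields of the scaling limit. In particular we have not identified the field of weights $(3/5,3/5)$ which should generate the flow. We expect $\A_m$ to be the vacuum sector of the massive perturbation by the same field, with the right movers appearing as kinks.

It would be interesting to iterate the construction. Zamolodchikov predicts a flow between any two neighbouring unitary minimal models, and Theorem \ref{thm:LW} supplies the kind of endomorphisms that is needed to define the next one. For lattice nets and loop group nets one expects a conserved current to take over the role of the supercurrent. In both cases the step to be generalized is Proposition \ref{prop:conv}.

\end{document}
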